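\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\op}{\operatorname}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Regulators of large degree number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For number fields of large degree $n$, Zimmert's bound of 1981 shows that the regulator is at least $(3.562\ldots)^{r_1}(3.172\ldots)^{r_2}e^{-o(n)}$. We raise the two constants to $3.899\ldots$ and $3.562\ldots$, unconditionally and for all number fields. Tsfasman and Vl\u{a}du\c{t} had obtained these values for families of bounded root discriminant that satisfy the Brauer--Siegel theorem. We also prove that they are the best constants which the discriminant-free form of Zimmert's method can give.

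We then use a recent zero-free half-plane for Dedekind zeta functions to exceed these constants in every family of bounded root discriminant. For root discriminants up to $10^{12}$ we obtain $3.96$ and $3.62$.
\end{abstract}

\maketitle

\section{Introduction}
A basic difficulty in the arithmetic of number fields is to separate the class number from the regulator. The class number formula controls their product, so lower bounds for regulators give upper bounds for class numbers. They also enter into volume estimates for arithmetic groups, where they are needed uniformly in the degree.

Let $K$ be a number field of degree $n=r_1+2r_2$. Write $R$ for its regulator, $w$ for its number of roots of unity, $d$ for the absolute value of its discriminant, and $\op{rd}(K)=d^{1/n}$. Remak \cite{Remak} showed that $R$ grows exponentially with $n$ for totally real fields. Zimmert \cite{Zimmert} proved exponential growth for all fields, by an analytic method. For large $n$ his result reads
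\[
R/w\ \geq\ (2e^{\gamma})^{r_1}(e^{2\gamma})^{r_2}e^{-o(n)}=(3.562\ldots)^{r_1}(3.172\ldots)^{r_2}e^{-o(n)},
\]
where $\gamma$ is Euler's constant. Friedman \cite{Friedman} later showed that $R/w>0.09$ for every $K$. A survey is given in \cite{Odlyzko}. As far as we know, Zimmert's asymptotic constants have remained the best ones valid for all number fields.

More is known for special families. Put
\[
c_1=\sqrt{\pi e^{1+\gamma}}=3.8999\ldots,\qquad c_2=2e^{\gamma}=3.5621\ldots.
\]
Tsfasman and Vl\u{a}du\c{t} \cite{TV} proved $R\geq c_1^{r_1}c_2^{r_2}e^{-o(n)}$ for families of bounded root discriminant in which the generalized Brauer--Siegel theorem holds. This covered certain towers, and under the generalized Riemann hypothesis it covered all families of bounded root discriminant. The Brauer--Siegel input can now be taken from the theorem of Cureton and Thorner \cite{CT} (see also the account in \cite{Banks}):
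\begin{equation}\label{halfplane}
\zeta_L(s)\neq0\quad\text{for every number field $L$ and all $s$ with $\op{Re}s>31/32$.}
\end{equation}

Two questions remain. Do the constants $c_1$ and $c_2$ hold for all number fields? And can they be exceeded in the families that Tsfasman and Vl\u{a}du\c{t} considered? We answer both questions affirmatively.

\begin{theorem}\label{MainResult}
There is an absolute constant $C$ such that every number field satisfies
\[
R/w\ \geq\ c_1^{r_1}c_2^{r_2}\exp(-Cn^{2/3}).
\]
\end{theorem}

The proof uses only the functional equation of one partial zeta function. In Theorem \ref{Optimal} we show that no test function independent of the discriminant gives better constants. To go further we need the discriminant, the explicit formula and \eqref{halfplane}.

\begin{theorem}\label{Beyond}
Fix $b$ with $0.982\leq b<1$. As $n\to\infty$ through number fields with $\log\op{rd}(K)\leq \frac1{2(1-b)}$, we have
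\[
R/w\ \geq\ (c_1b^{-0.866})^{r_1}(c_2b^{-1})^{r_2}e^{-o(n)}.
\]
In particular, $R/w\geq 3.96^{r_1}\,3.62^{r_2}$ if $\op{rd}(K)\leq10^{12}$ and $n$ is sufficiently large.
\end{theorem}

Two ideas below are borrowed from OpenAI's determination of the asymptotic Cohn--Elkies bound for sphere packings \cite{OpenAI}. One is to perturb a gamma factor so that it loses nearly all of its decay on a chosen vertical line, and then to read off signs at real saddle points. The other is to prove the converse bound by the maximum principle in a strip. Our test functions are holomorphic only in a strip, and their tails are governed by poles.

\section{Remark on Zimmert's method}
Put
\[
\Gamma_K(s)=\bigl(\pi^{-s/2}\Gamma(s/2)\bigr)^{r_1}\bigl((2\pi)^{-s}\Gamma(s)\bigr)^{r_2},\qquad \kappa=2^{r_1}R/w.
\]
Let $Z(s)=\sum N\fa^{-s}$ and $Z^*(s)=\sum N\fb^{-s}$. Throughout, $\fa$ runs over the nonzero principal integral ideals, and $\fb$ over the integral ideals in the class of the different. By Hecke's theorem \cite[Ch.~XIII]{Lang},
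\begin{equation}\label{FE}
d^{s/2}\Gamma_K(s)Z(s)=d^{(1-s)/2}\Gamma_K(1-s)Z^*(1-s).
\end{equation}
This function is holomorphic apart from simple poles at $0$ and $1$, with residues $-\kappa$ and $\kappa$. Away from the poles it is bounded in vertical strips.

We write $\int_{(\sigma)}$ for $\frac1{2\pi i}\int_{\sigma-i\infty}^{\sigma+i\infty}$. Let $G\not\equiv0$ be holomorphic on a strip $-\eta\leq\op{Re}s\leq1+\eta$ with $\eta>0$, real on the real axis, and of finite order. Suppose that $\Gamma_K(s)G(s)$ and $\Gamma_K(s)G(1-s)$ are $O(|s|^{-2})$ on the line $\op{Re}s=1+\eta$. By Stirling's formula and the Phragm\'en--Lindel\"of principle, the same bound holds in the whole strip for $|\op{Im}s|\geq1$. So the functions
\[
k(x)=\int_{(\sigma)}\Gamma_K(s)G(s)x^{-s}\,ds,\qquad k^*(x)=\int_{(\sigma)}\Gamma_K(s)G(1-s)x^{-s}\,ds
\]
do not depend on $\sigma\in(0,1+\eta]$, and Mellin inversion holds for $0<\op{Re}s<1+\eta$. We call $G$ \emph{admissible} if
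\[
k(x)\geq0\ \text{ for }x\geq1,\qquad k^*(x)\leq0\ \text{ for }x>0.
\]
This condition depends only on the signature. Since $\Gamma_K(\sigma)G(1-\sigma)=\int_0^\infty k^*(x)x^{\sigma-1}dx$, it implies $G(0)<0$ and $G(1)\leq0$. The following argument goes back to Zimmert.

\begin{proposition}\label{Method}
If $G$ is admissible, then $\kappa\geq k(1)/|G(0)|$.
\end{proposition}

\begin{proof}
Integrate $\Gamma_K(s)Z(s)G(s)$ along $\op{Re}s=1+\eta$ and move the line to $\op{Re}s=-\eta$. The integrand is $O(|s|^{-2})$ on both lines, so the Phragm\'en--Lindel\"of principle justifies the shift. Using \eqref{FE} on the left-hand line, we get
\[
\sum_\fa k(N\fa)=\kappa d^{-1/2}G(1)-\kappa G(0)+d^{-1/2}\sum_\fb k^*(N\fb/d).
\]
The left side is at least $k(1)$, and the right side is at most $\kappa|G(0)|$.
\end{proof}

We shall determine the strength of this inequality.

\begin{theorem}\label{Optimal}
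For all sufficiently large $n$ and every signature,
\[
\sup_{G\ \mathrm{admissible}}\ \frac{k(1)}{2^{r_1}|G(0)|}=c_1^{r_1}c_2^{r_2}\exp\bigl(O(n^{2/3})\bigr).
\]
\end{theorem}

The implied constants in the estimates of Sections \ref{SecGamma} to \ref{SecUpper} are absolute.

\section{A modified gamma factor}\label{SecGamma}
The function $\Gamma_K$ decays exponentially on vertical lines. We need much less decay than this, and giving up the surplus improves the constants.

\subsection{Constructing the factor}
For $\op{Re}s>0$ we have
\[
(\log\Gamma_K)''(s)=\int_0^\infty ae^{-sa}\nu(a)\,da,\qquad \nu(a)=\frac{r_1}{1-e^{-2a}}+\frac{r_2}{1-e^{-a}}.
\]
From $\max(1,1/y)\leq(1-e^{-y})^{-1}\leq1+1/y$ we get
\begin{equation}\label{nu}
\tfrac n4(1+1/a)\leq\nu(a)\leq n(1+1/a).
\end{equation}

Let $b,b'\in[\frac34,\frac32]$ and $\omega=b+b'-1$. On the strip $1-b'\leq\op{Re}s\leq b$ put
\[
u(a,s)=\frac{e^{-ba}\sinh((s+b'-1)a)+e^{-b'a}\sinh((b-s)a)}{\sinh\omega a}.
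\]
Define a holomorphic function $H=H_{b,b'}$ near this strip by
\[
H''(s)=-\int_0^\infty a\,u(a,s)\nu(a)\,da,\qquad H(\tfrac12)=H'(\tfrac12)=0.
\]
Then $H''\leq0$ on the real axis, and $H_{b,b'}(1-s)=H_{b',b}(s)$. In the strip we have
\[
|\partial_su|\leq2ae^{-3a/4}\coth\omega a\ll(1+a)e^{-3a/4}.
\]
Thus $H'''\ll n$ there, and $e^{\pm H}$ has finite order. On the part of the strip with $\op{Re}s>0$ we set
\[
E(s)=E_{b,b'}(s)=\Gamma_K(s)e^{H(s)},\qquad \ell(s)=\log E(s),\qquad x(\sigma)=e^{\ell'(\sigma)}.
\]

\begin{lemma}\label{Decay}
Let $\sigma>0$ and $1-b'\leq\sigma\leq b$, and put $N=n(b-\sigma)/96$. For real $t$ we have $|E(b+it)|=E(b)$ and
\begin{gather*}
|E(\sigma+it)|\leq E(\sigma)(1+t^2/\sigma^2)^{-N},\\
\ell'''(\sigma+it)\ll n/\sigma^3,\qquad 2N/\sigma^2\leq\ell''(\sigma)\ll N/\sigma^2.
\end{gather*}
\end{lemma}

\begin{proof}
The function $f(a,s)=e^{-sa}-u(a,s)$ is a real combination of $e^{sa}$ and $e^{-sa}$. Comparing values at $s=b$ and $s=1-b'$ gives
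\begin{equation}\label{fformula}
f(a,s)=\bigl(e^{-sa}-e^{-(2b-s)a}\bigr)\varrho(a),\qquad \varrho(a)=\frac{1-e^{-(2b'-1)a}}{1-e^{-2\omega a}}.
\end{equation}
Here $\varrho(a)\geq(2b'-1)/2\omega\geq1/8$. We have $\ell''(s)=\int_0^\infty af(a,s)\nu(a)\,da$ and $\op{Re}f(a,\sigma+it)=f(a,\sigma)\cos ta$. Integrating twice in $t$, we find
\begin{equation}\label{levy}
-\log\frac{|E(\sigma+it)|}{E(\sigma)}=\int_0^\infty(1-\cos ta)f(a,\sigma)\nu(a)\,\frac{da}a.
\end{equation}
This vanishes for $\sigma=b$. In general, $f(a,\sigma)/a\geq\frac18\int_\sigma^be^{-va}dv$. Put
\[
m(v)=\log(1+t^2/v^2)=2\int_0^\infty(1-\cos ta)e^{-va}\,\frac{da}{a}.
\]
By \eqref{nu}, and because $m$ is nonnegative and nonincreasing, \eqref{levy} is at least
\[
\frac n{64}\Bigl(m(\sigma)-m(b)+\int_\sigma^bm(v)\,dv\Bigr)\geq\frac n{64}\min(1,b-\sigma)\,m(\sigma)\geq Nm(\sigma).
\]
This proves the decay estimate. Letting $t\to0$ gives the lower bound for $\ell''(\sigma)$. The bound for $\ell'''$ follows from \eqref{nu} and $H'''\ll n$. Since $\ell''(b)=0$, integrating it from $\sigma$ to $b$ gives the upper bound for $\ell''(\sigma)$.
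\end{proof}

In particular, $\ell$ is convex and $x(\sigma)$ is increasing. If $b'\geq1$, then $x(\sigma)\to0$ as $\sigma\to0$, because $\Gamma_K$ has a pole at $0$. Convexity also gives
\begin{equation}\label{convex}
E(\tau)y^{-\tau}\leq E(\sigma)y^{-\sigma}\qquad\text{if $\sigma\leq\tau$ and $y\geq x(\tau)$.}
\end{equation}

\subsection{Signs at saddle points}

\begin{lemma}\label{Saddle}
There is an absolute constant $B$ with the following property. Let $0<\eps\leq1$ and $n\eps^3\geq B$, and let $\sigma\leq b-\eps$ be as in Lemma \ref{Decay}. Let $p_1,p_2$ be real rational functions such that $p_j(\sigma)>0$ and
\begin{equation}\label{amplitude}
\left|\frac{p_j(\sigma+it)}{p_j(\sigma)}-1\right|\leq\frac{2|t|}{\sigma\eps}\qquad\text{for all real }t.
\end{equation}
Then $\int_{(\sigma)}E(s)p_1(s)p_2(s)x(\sigma)^{-s}\,ds>0$.
\end{lemma}

\begin{proof}
The integral is real. Divide the integrand by its value at $\sigma$, and put $s=\sigma+i\sigma y/\sqrt N$. We have $N\geq n\eps/96$, so $nN^{-3/2}$ and $\eps^{-1}N^{-1/2}$ are both $O(B^{-1/2})$. By Taylor's formula and Lemma \ref{Decay}, the normalized integrand is
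\[
\exp\bigl(-vy^2/2+O(|y|^3B^{-1/2})\bigr)\prod_{j=1}^2\bigl(1+O(|y|B^{-1/2})\bigr),
\]
where $v=\sigma^2\ell''(\sigma)/N$ satisfies $2\leq v\ll1$. For large $B$ we have $N\geq2$, and the integrand is also bounded in modulus by the integrable function $(1+|y|)^2(1+y^2/2)^{-2}$. Hence its integral over $y$ is $\sqrt{2\pi/v}+o(1)$ as $B\to\infty$, uniformly in all the other parameters.
\end{proof}

\subsection{Computing the constants}
Define
\[
A(b)=-\frac{\Gamma_K'}{\Gamma_K}(1)+\int_0^\infty\Bigl(\frac{b(1-e^{-a})}{\sinh ba}-e^{-a}\Bigr)\nu(a)\,da.
\]

\begin{lemma}\label{Value}
For $b'\geq1$ we have
\begin{equation}\label{value}
\ell(b)-b\ell'(b)-H(0)=\log\Gamma_K(1)+A(b)+O\bigl(n(b'-1)\bigr).
\end{equation}
Moreover $2^{-r_1}\Gamma_K(1)e^{A(1)}=c_1^{r_1}c_2^{r_2}$ and $A'(b)\ll n$. For $b\leq1$,
\begin{equation}\label{gain}
A(b)\geq A(1)+(0.866\,r_1+r_2)\log(1/b).
\end{equation}
\end{lemma}

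\begin{proof}
The derivative of $F(\sigma)-\sigma F'(\sigma)$ is $-\sigma F''(\sigma)$. So the left side of \eqref{value} equals
\[
\log\Gamma_K(1)-\frac{\Gamma_K'}{\Gamma_K}(1)+\int_0^\infty\Bigl(a\int_0^b\sigma u(a,\sigma)\,d\sigma-a\int_1^b\sigma e^{-\sigma a}\,d\sigma\Bigr)\nu(a)\,da.
\]
In \eqref{fformula} we have $\partial\varrho/\partial b'\ll(1+a)e^{-a}$ for $b'\geq1$. We may therefore replace $b'$ by $1$, at the cost of the stated error. Using $\partial_\sigma^2u=a^2u$, the two inner terms then become
\begin{align*}
a\int_0^b\sigma u\,d\sigma&=\frac{b(1-e^{-a})}{\sinh ba}-be^{-ba}+\frac{e^{-a}-e^{-ba}}a,\\
a\int_1^b\sigma e^{-\sigma a}\,d\sigma&=e^{-a}-be^{-ba}+\frac{e^{-a}-e^{-ba}}a.
\end{align*}
This proves \eqref{value}.

For $b=1$, the integral in $A(b)$ is
\[
\int_0^\infty\Bigl(\frac{r_1e^{-a}}{(1+e^{-a})^2}+\frac{r_2e^{-a}}{1+e^{-a}}\Bigr)da=\frac{r_1}2+r_2\log2.
\]
Thus $A(1)=\frac{r_1}2\log(4\pi e^{1+\gamma})+r_2\log(4\pi e^\gamma)$. As $\Gamma_K(1)=(2\pi)^{-r_2}$, we obtain $c_1$ and $c_2$.

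Finally, let $g(y)=-(y/\sinh y)'$. This function is nonnegative and has integral $1$ over $(0,\infty)$. We have
\[
-bA'(b)=\int_0^\infty g(y)\Bigl(\frac{r_1}{1+e^{-y/b}}+r_2\Bigr)dy,
\]
so $A'(b)\ll n$. For $b\leq1$, the coefficient of $r_1$ is at least
\[
\int_0^\infty\frac{g(y)\,dy}{1+e^{-y}}=\frac12+\frac12\int_0^1\frac{1-t^2}t\op{artanh}t\,dt=\frac14+\frac{\pi^2}{16}>0.866.
\]
Here we integrated by parts and put $t=\tanh(y/2)$. This gives \eqref{gain}.
\end{proof}

\section{Finding test functions with the right signs}\label{SecTest}
Let $0<\eps\leq1/8$ and $n\eps^3\geq B$. We enlarge the absolute constant $B$ when necessary. Put $b'=1+4\eps$, and choose $b$ and $\xi$ in one of two ways:
\begin{enumerate}
\item[Case I:] $b=1+4\eps$ and $\xi=1$;
\item[Case II:] $\frac34\leq b<1$ and $\xi=b-3\eps$.
\end{enumerate}
The symbols $H$, $E$, $\ell$ and $x(\sigma)$ refer to the pair $(b,b')$. We write $E^*$ and $x^*(\sigma)$ for the functions attached to $(b',b)$, so that $E^*(s)=\Gamma_K(s)e^{H(1-s)}$. Set
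\[
\beta=b-2\eps,\qquad\tau=b-\eps,\qquad X=1/x(\tau),
\]
and define
\begin{equation}\label{Gdef}
G(s)=\frac{(s-\xi)\,e^{H(s)}X^s}{(\beta-s)(s+2\eps)}.
\end{equation}
In both cases we let $k^*(x)=\int_{(1+\eps)}\Gamma_K(s)G(1-s)x^{-s}\,ds$.

\begin{proposition}\label{Dual}
In Case I, $k^*(x)<0$ for all $x>0$. In Case II, $k^*(x)<0$ whenever $Xx\geq x^*(1-b+4\eps)$.
\end{proposition}

\begin{proof}
We have $k^*(x)=-XJ(Xx)$, where
\[
J(y)=\int_{(1+\eps)}\frac{E^*(s)P(s)}{1+2\eps-s}\,y^{-s}\,ds,\qquad P(s)=\frac{s-1+\xi}{s-1+\beta}.
\]
Below we take $\sigma>0$ in Case I, and $\sigma\geq1-b+4\eps$ in Case II. Then $P(\sigma)>0$ and
\[
\left|\frac{P(\sigma+it)}{P(\sigma)}-1\right|\leq\frac{|t|}{\sigma-1+\xi}.
\]
The denominator equals $\sigma$ in Case I and is at least $\eps$ in Case II. So $P$ satisfies \eqref{amplitude}. We show that $J(y)>0$ in three ranges.

First let $y=x^*(\sigma)$ with $\sigma\leq1+\eps$. We move the line of integration to $\op{Re}s=\sigma$ and cross no pole. The function $1/(1+2\eps-s)$ also satisfies \eqref{amplitude}, so $J(y)>0$ by Lemma \ref{Saddle}.

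Next, we have
\[
\frac d{dy}\bigl(y^{1+2\eps}J(y)\bigr)=y^{2\eps}\int_{(\sigma)}E^*(s)P(s)y^{-s}\,ds.
\]
By Lemma \ref{Saddle}, this is positive at $y=x^*(\sigma)$ for $1+\eps\leq\sigma\leq1+3\eps$. Hence $J$ stays positive up to $x^*(1+3\eps)$.

Finally, let $y\geq x^*(1+3\eps)$. Move the line to $\op{Re}s=1+3\eps$, where $|P|\leq1$. Lemma \ref{Decay} and \eqref{convex} give
\[
J(y)=E^*(1+2\eps)\,y^{-1-2\eps}\Bigl(P(1+2\eps)+O\bigl((n\eps^3)^{-1/2}\bigr)\Bigr).
\]
Since $P(1+2\eps)\geq1/2$, this is positive for large $B$.
\end{proof}

We record two more estimates, valid in both cases. The rational factor in \eqref{Gdef} has modulus at most $4$ on $\op{Re}s=\tau$. So Lemma \ref{Decay} and \eqref{convex} give
\begin{equation}\label{online}
|\Gamma_K(\tau+it)G(\tau+it)|\leq4E(\beta)X^\beta(1+t^2/\tau^2)^{-n\eps/96}.
\end{equation}
Also, $G(0)<0$ and $|G(0)|\leq e^{H(0)}/2\eps$. By convexity,
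\[
\ell(\beta)-\beta\ell'(\tau)\geq\ell(\tau)-\tau\ell'(\tau)\geq\ell(b)-b\ell'(b).
\]
Lemma \ref{Value} therefore yields
\begin{equation}\label{ratio}
\frac{E(\beta)X^\beta}{|G(0)|}\geq2\eps\,\Gamma_K(1)\exp\bigl(A(b)-O(n\eps)\bigr).
\end{equation}

\section{A lower bound for the regulator}

\begin{proof}[Proof of Theorem \ref{MainResult} and of the lower bound in Theorem \ref{Optimal}]
Put $\eps=(B/n)^{1/3}$. If $\eps>1/8$, then $n$ is bounded, and Theorem \ref{MainResult} follows from Friedman's bound $R/w>0.09$. Otherwise take $G$ as in Case I. By Lemma \ref{Decay}, it meets the analytic requirements of Section 2 with $\eta=\eps$. By Proposition \ref{Dual}, $k^*<0$ everywhere.

For $x\geq1$, move the line in the integral for $k(x)$ to $\op{Re}s=\tau$, crossing the pole at $\beta$. By \eqref{online},
\[
k(x)=E(\beta)X^\beta x^{-\beta}\Bigl(\frac{2\eps}b+O\bigl((n\eps)^{-1/2}\bigr)\Bigr).
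\]
The error term is $O(\eps B^{-1/2})$, so the last factor is at least $\eps/2$. Thus $G$ is admissible. By \eqref{ratio} and Lemma \ref{Value},
\[
\frac{k(1)}{2^{r_1}|G(0)|}\geq\eps^2c_1^{r_1}c_2^{r_2}e^{-O(n\eps)}\geq c_1^{r_1}c_2^{r_2}e^{-O(n^{2/3})}.
\]
By Proposition \ref{Method}, the left side is at most $R/w$.
\end{proof}

\section{An upper bound for admissible test functions}\label{SecUpper}

\begin{proof}[Proof of the upper bound in Theorem \ref{Optimal}]
Let $G$ be any admissible function, and put
\[
M=\int_0^\infty|k(x)|\,dx,\qquad M^*=\int_0^\infty|k^*(x)|\,dx=\Gamma_K(1)|G(0)|.
\]
Both numbers are finite and positive. Write $T=M/M^*$. On $\op{Re}s=1$, Mellin inversion gives $|\Gamma_K(s)G(s)|\leq M$ and $|\Gamma_K(s)G(1-s)|\leq M^*$.

We use the modified gamma factor with $b=b'=1$. Then $H(s)=H(1-s)$ and $|E(1+it)|=E(1)$. So the function $E(1)G(s)e^{-H(s)}$ is bounded by $M$ on $\op{Re}s=1$ and by $M^*$ on $\op{Re}s=0$. It has finite order, and the three lines theorem gives
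\[
|\Gamma_K(s)G(s)|\leq M^*T^{\sigma}|E(s)|/E(1)\qquad(0<\sigma=\op{Re}s\leq1).
\]
Take $\sigma=1-\delta$ with $\delta=n^{-1/3}$, and put $\mu=E(\sigma)/E(1)$. For large $n$ we have $n\delta\geq96$, so Lemma \ref{Decay} gives
\begin{equation}\label{pointwise}
|k(x)|\leq M^*T^\sigma\mu\,x^{-\sigma}\qquad(x>0).
\end{equation}

Now $\int_0^\infty k(x)\,dx=\Gamma_K(1)G(1)\leq0$. The negative part of $k$ therefore has mass at least $M/2$, and it is supported in $[0,1]$. By \eqref{pointwise},
\[
M/2\leq M^*T^\sigma\mu/\delta,\qquad\text{that is,}\qquad T^\delta\leq2\mu/\delta.
\]
Substituting this in \eqref{pointwise} at $x=1$, we get $k(1)\leq M^*(2\mu/\delta)^{1/\delta}$.

Since $H(0)=H(1)$, equation \eqref{value} says that $\ell'(1)=-A(1)$. Also $\ell''(1)=0$, so $\log\mu=\delta A(1)+O(n\delta^3)$. Hence
\[
\frac{k(1)}{|G(0)|}\leq\Gamma_K(1)\exp\bigl(A(1)+O(n^{1/3}\log n)\bigr),
\]
and Lemma \ref{Value} completes the proof.
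\end{proof}

\section{Lower bounds for fields of bounded root discriminant}
We now use Case II. The pole $\beta$ then lies to the left of $1$, where the series for $Z(s)$ diverges. We shall show that, if the regulator is small, $Z(s)$ is nevertheless close there to a convergent series with positive coefficients.

In this section $\theta=31/32$, the number $b\in[0.982,1)$ is fixed, and $\log d\leq n/(2(1-b))$. Fix $0<\eps\leq10^{-5}$ and put
\[
\Delta=\tfrac12\log d-A(b).
\]

\subsection{The contribution of small primes}

\begin{lemma}\label{Lbound}
There is an absolute constant $c_0>0$ such that, for every $\eta>0$ and all $n$ sufficiently large in terms of $b,\eps,\eta$, we have $\Delta\geq c_0n$ and
\[
|Z(\theta+\eps+it)|\leq e^{0.7\Delta}(|t|+2)^{\eta n}\qquad\text{for all real }t.
\]
\end{lemma}

\begin{proof}
We apply the explicit formula \cite{Poitou} for $\zeta_K$ with
\[
F(a)=\frac{e^{-(a/c)^2}}{\cosh((\theta-\frac12)a)}.
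\]
This is the test function of \cite[Theorem 3.1]{KM}, adapted to a narrower strip. The real part of $\int_{-\infty}^\infty F(a)e^{(s-1/2)a}\,da$ is positive on the lines $\op{Re}s=\theta$ and $\op{Re}s=1-\theta$, and hence is nonnegative between them. By \eqref{halfplane}, all nontrivial zeros lie in this strip. Discarding their contribution leaves
\begin{align*}
\tfrac12\log d\geq{}&-\frac{\Gamma_K'}{\Gamma_K}(1)+\int_0^\infty\bigl(F(a)e^{-a/2}-e^{-a}\bigr)\nu(a)\,da\\
&+\sum_{\fp}\sum_{m\geq1}\frac{\log N\fp}{N\fp^{m/2}}F(m\log N\fp)-2\int_0^\infty F(a)\cosh\frac a2\,da.
\end{align*}
The inequality $b\sinh((1-b)a)\leq(1-b)\sinh ba$ is equivalent to
\[
\frac{b(1-e^{-a})}{\sinh ba}\leq\frac{e^{-a/2}}{\cosh((b-\frac12)a)}.
\]
Since $b\geq0.982>\theta$, the first two terms on the right of the explicit formula tend, as $c\to\infty$, to at least $A(b)+2c_0n$, with $c_0>0$ absolute. Fix $Q\geq2$. There are at most $nQ^2$ primes of norm at most $Q^2$. Taking first $c$ and then $n$ large, we obtain
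\begin{equation}\label{primes}
\sum_{N\fp\leq Q^2}\alpha(N\fp)\leq\Delta-c_0n,\qquad\alpha(q)=\sum_{m\geq1}\frac{2\log q}{q^{\theta m}+q^{(1-\theta)m}}.
\end{equation}
In particular $\Delta\geq c_0n$. We also have
\begin{equation}\label{seven}
-\log(1-q^{-\theta})\leq0.7\,\alpha(q)\qquad\text{for every integer } q\geq2.
\end{equation}
For $q\geq3$ this holds term by term, because $1+q^{(1-2\theta)m}\leq1.4\,m\log q$. For $q=2$, the left side is less than $0.72$, while the first five terms of $\alpha(2)$ add up to more than $1.04$.

The function $Z$ is the average of the $L(s,\chi)$ over the characters $\chi$ of the class group. Let $L$ denote $L(s,\chi)$ for $\chi\neq1$, or $\zeta_K/\zeta$ for $\chi=1$. Applying \eqref{halfplane} to $\Q$ and to the Hilbert class field of $K$, we see that $\log L$ is holomorphic for $\op{Re}s>\theta$. The convexity bound and the Borel--Carath\'eodory inequality give
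\[
\log L(s)\ll_\eps\log d+n\log(|t|+2)\ll_{b}n\log(|t|+2)
\]
for $\op{Re}s\geq\theta+\eps/2$ and $t=\op{Im}s$. For $\chi=1$, one applies them separately to $(s-1)\zeta_K(s)$ and $(s-1)\zeta(s)$.

Let $\op{Re}s=\theta+\eps$. Move the line in $\int_{(2)}\log L(s+z)\Gamma(z)Q^z\,dz$ to $\op{Re}z=-\eps/2$. This gives
\[
\log|L(s)|\leq\sum_{\fp,m}\frac{e^{-N\fp^m/Q}}{m\,N\fp^{m\theta}}+O_Q(1)+O_{b,\eps}\bigl(Q^{-\eps/2}n\log(|t|+2)\bigr).
\]
The primes of norm greater than $Q^2$ contribute $O(nQe^{-Q})$. By \eqref{primes} and \eqref{seven}, the others contribute at most $0.7\Delta$. Since $\zeta(s)\ll|t|+2$ on our line, the lemma follows on choosing $Q$ large and then $n$ large.
\end{proof}

\subsection{Passing the line $\op{Re}s=1$}

\begin{proof}[Proof of Theorem \ref{Beyond}]
We shall prove that, for every sufficiently small fixed $\eps$ and all large $n$,
\begin{equation}\label{goal}
\kappa\geq\Gamma_K(1)\exp\bigl(A(b)-O(n\eps)\bigr),
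\end{equation}
with an absolute implied constant. We may assume that $\kappa\leq\Gamma_K(1)e^{A(b)}$. The residue of $Z$ at $1$ then satisfies
\[
\lambda=\frac{\kappa}{\sqrt d\,\Gamma_K(1)}\leq e^{-\Delta}.
\]
Take $G$ as in Case II of Section \ref{SecTest}, and put $\eta=\min(\eps/96,c_0/1000)$.

\emph{Step 1: the dual sum is negative.}
Put $\sigma_1=1-b+4\eps$. Since $1-\sigma_1<\tau$ and $H''\leq0$,
\begin{align*}
-\log\bigl(x(\tau)x^*(\sigma_1)\bigr)&=-\frac{\Gamma_K'}{\Gamma_K}(\tau)-\frac{\Gamma_K'}{\Gamma_K}(\sigma_1)-H'(\tau)+H'(1-\sigma_1)\\
&\geq n+\frac n{2\sigma_1}.
\end{align*}
Here we used $-\frac{\Gamma_K'}{\Gamma_K}(\tau)\geq-\frac{\Gamma_K'}{\Gamma_K}(1)\geq n$, and $-\frac{\Gamma'}{\Gamma}(y)\geq1/y$ for $0<y\leq0.4$. For small $\eps$ we have $n+n/(2\sigma_1)\geq\log d$. So $X/d\geq x^*(\sigma_1)$, and Proposition \ref{Dual} gives $k^*(N\fb/d)<0$ for every $\fb$.

\emph{Step 2: approximation by a positive series.}
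Let $Y=e^{54\Delta}$, and put
\[
W(y)=\int_{(2)}e^{\eta nz^2}y^{-z}\,\frac{dz}z,\qquad Z_Y(s)=\sum_\fa W(N\fa/Y)\,N\fa^{-s}.
\]
The number $W(y)$ is the probability that a centered normal variable of variance $2\eta n$ exceeds $\log y$. Thus $Z_Y$ converges everywhere and has positive coefficients, and
\[
Z_Y(\beta)\geq\tfrac12,\qquad|Z_Y(\tau+it)|\leq Z_Y(\beta).
\]
Let $\op{Re}s\in\{\beta,\tau\}$ and $t=\op{Im}s$. In the formula
\[
Z_Y(s)=\int_{(2)}Z(s+z)e^{\eta nz^2}Y^z\,\frac{dz}z
\]
we move the line to $\op{Re}(s+z)=\theta+\eps$, crossing poles at $z=1-s$ and $z=0$. Lemma \ref{Lbound} and the inequality $(1+|v|)e^{-v^2/2}\leq e^{1/2}$ give
\[
Z(s)-Z_Y(s)\ll_\eps e^{2\eta n}\bigl(\lambda Y^{1-\beta}+e^{0.7\Delta}Y^{\theta+\eps-\beta}(|t|+2)^{\eta n}\bigr).
\]
Our parameters satisfy $54(1-\beta)<0.98$ and $54(\beta-\theta-\eps)>0.71$. Therefore
\begin{equation}\label{approx}
Z(s)-Z_Y(s)\ll_\eps e^{2\eta n-0.01\Delta}(|t|+2)^{\eta n}.
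\end{equation}

\emph{Step 3: the contour shift.}
Integrate $\Gamma_K(s)Z(s)G(s)$ along $\op{Re}s=\tau$ and move the line to $\op{Re}s=-\eps$. On the first line, the integrand is $O(|s|^{-2})$ by \eqref{online} and \eqref{approx}. On the second line, the same holds by \eqref{FE} and Lemma \ref{Decay} applied to $E^*$. So the Phragm\'en--Lindel\"of principle justifies the shift. We cross poles at $\beta$ and $0$, and find
\[
\frac\eps bE(\beta)X^\beta Z(\beta)+\int_{(\tau)}\Gamma_K(s)Z(s)G(s)\,ds=\kappa|G(0)|+\frac1{\sqrt d}\sum_\fb k^*(N\fb/d).
\]
By Step 1, the right side is at most $\kappa|G(0)|$. On the left side we use \eqref{online} and \eqref{approx}. Since $\eta\leq\eps/96$ and $(|t|+2)^2\leq5(1+t^2/\tau^2)$, we obtain
\[
\frac{\kappa|G(0)|}{E(\beta)X^\beta}\geq\Bigl(\eps-O\bigl((n\eps)^{-1/2}\bigr)\Bigr)Z_Y(\beta)-O_\eps\bigl(e^{3\eta n-0.01\Delta}\bigr).
\]
As $\Delta\geq c_0n\geq1000\eta n$, this is at least $\eps/4$ for large $n$. Now \eqref{ratio} gives \eqref{goal}.

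Since $\eps$ can be taken arbitrarily small, \eqref{goal} and Lemma \ref{Value} prove the first assertion of the theorem. For the second, take $b=0.982$. Then
\[
\frac1{2(1-b)}>27.7>\log10^{12},\qquad c_1b^{-0.866}>3.961,\qquad c_2b^{-1}>3.627.\qedhere
\]
\end{proof}

\section{Summary of results and concluding remarks}
The bound $R/w\geq c_1^{r_1}c_2^{r_2}e^{-O(n^{2/3})}$ holds for every number field, and admissible test functions cannot improve $c_1$ or $c_2$. In terms of the class number $h$, the bound says that
\[
h\ \leq\ \frac{\sqrt d\ \op{Res}_{s=1}\zeta_K(s)}{(4\pi e^{1+\gamma})^{r_1/2}(4\pi e^\gamma)^{r_2}}\,e^{O(n^{2/3})}.
\]
The constants in the denominator are those of Odlyzko's unconditional discriminant bound. These results do not depend on \eqref{halfplane}.

Theorem \ref{Beyond} uses \eqref{halfplane} to gain a further exponential factor in each family of bounded root discriminant. The gain in the constants shrinks as the bound on the root discriminant grows. This happens because, in Case II, we control the sign of $k^*$ only away from $0$. We have not proved that a single pair of constants larger than $c_1$ and $c_2$ works for all number fields, and the best possible constants remain unknown.

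\end{document}
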